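\documentclass{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\def\EE{\mathbb E}
\def\ZZ{\mathbb Z}
\def\eps{\varepsilon}
\def\phi{\varphi}
\def\cS{\mathcal S}
\def\cE{\mathcal E}
\def\cU{\mathcal U}
\def\cJ{\mathcal J}
\def\cI{\mathcal I}
\def\cG{\mathcal G}
\begin{document}
\title{Primes without prime neighbours}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
In every base, a positive proportion of the primes become composite whenever one digit is inserted, deleted or changed. This confirms a prediction of Tao. The same method answers a question of Erd\H os: for a positive proportion of the primes $p$, all the numbers $p-k!$ with $k!<p$ are composite.
\end{abstract}
\maketitle

\section{Introduction}

Erd\H os \cite{E} showed that infinitely many primes become composite whenever one of their decimal digits is changed. Tao \cite{T} proved that, in any base, a positive proportion of the primes behave in this way. In Section 3 of his paper he predicted that there should also be infinitely many primes that become composite whenever a digit is \emph{inserted}, at any place. We prove this, and allow for deletions as well.

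\begin{theorem}\label{digits}
Let $g\ge2$. The primes $p$ with the following property have positive lower density among all primes. Every number other than $p$ that arises from the base $g$ expansion of $p$ by inserting, deleting or changing a single digit is composite.
\end{theorem}

Earlier results of this kind rest on congruences. A change of digit replaces $p$ by $p+cg^j$, and these shifts are periodic in $j$ modulo any prime not dividing $g$. A suitable congruence condition on $p$ therefore disposes of all of them, or of so many that an upper bound sieve deals with the rest. In this way Hopper and Pollack \cite{HP} (see also Sun \cite{S}) allowed a bounded number of digits to be added at the two ends, and Filaseta and Southwick \cite{FS} allowed leading zeros to be changed. In contrast, inserting the digit $c$ at the place $j$ produces
$$ p+g^j\big((g-1)\lfloor p/g^j\rfloor+c\big), $$
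and here the shift depends on all digits to the left of that place. Filaseta, Kozek, Nicol and Selfridge \cite{FKNS} constructed infinitely many \emph{composite} numbers, coprime to $10$, that remain composite after any insertion. We know of no earlier result that provides infinitely many primes with this property, or with its analogue for deletions.

Our argument does not use covering congruences, and so it applies to other shifts. Erd\H os asked whether there are infinitely many primes $p$, such as $101$ and $211$, for which $p-k!$ is composite whenever $k!<p$. The question is recorded by Guy \cite[A2]{Guy} and is Problem 1059 in \cite{B}. The answer is yes.

\begin{theorem}\label{fact}
The primes $p$ for which $p-k!$ is composite for all $k\ge1$ with $k!<p$ have positive lower density among all primes.
\end{theorem}

This is a special case of a statement about arbitrary linear forms.

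\begin{theorem}\label{forms}
For each $\lambda\ge2$ there is a number $c(\lambda)>0$ such that the following holds for all large $x$. Let $(a_i,b_i)$ be distinct pairs of coprime integers with $1\le a_i,|b_i|\le x^\lambda$ and
\begin{equation}\label{mass}
\sum_i \frac{a_i|b_i|}{\phi(a_i|b_i|)}\le\lambda\log x .
\end{equation}
Then there are at least $c(\lambda)x/\log x$ primes $p\in[x/2,x]$ for which all the numbers $|a_ip+b_i|$ are composite.
\end{theorem}

Since $m/\phi(m)\ll\log\log 3m$, the theorem covers every family of $O(\log x/\log\log x)$ such pairs. We show at the end of the paper that this order of magnitude cannot be increased. Larger families are admissible when their coefficients have few small prime factors on average. For example, the pairs $(a,1)$ with $a\le C\log x$ give the following.

\begin{corollary}
For each $C>0$, the primes $p$ for which the least prime congruent to $1$ modulo $p$ exceeds $Cp\log p$ have positive lower density among all primes.
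\end{corollary}

The densities that we obtain are very small, and we do not show that natural densities exist.

The proofs use a non-negative weight under which few of the neighbours of $p$ are prime. The idea is due to OpenAI \cite{O}, where it is shown that a positive proportion of prime gaps exceed $C\log p$. The weight there is the square of a signed sum, over subsets of an interval, of smooth divisor sums of Maynard's type \cite{M}. Terms belonging to subsets of adjacent sizes almost cancel when one of the shifts is prime, and a fourth moment leads to a positive proportion. The weight in Section 2 is a discrete variant of this construction. Radomskii \cite{R1,R2} has used related truncated products of divisor sums, with arbitrary large shifts, to construct integers that are not the sum of a prime and an element of a given thin set.

In our setting the variable must be prime, and for Theorem \ref{digits} the shifts move with the variable. They are constant only on blocks of length about $x^\eta$, where $\eta$ is small. In Section 3 we show that primes may nevertheless be counted block by block, provided that the weight has a small Fourier $\ell^1$-norm. The use of such norms for digital problems is familiar, see Harman and K\'atai \cite{HK}. In Section 4 we average the local factors, control their fluctuations with a polynomial damping factor, and prove Theorems \ref{fact} and \ref{forms}. Insertions and deletions among the last digits cannot be built into the weight. They are removed in Section 5 by an upper bound sieve whose level is much larger than the length of a block.

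\section{A sieve weight}

Throughout, $x$ is large, $p$ and $\ell$ denote primes, and $e(\alpha)=\exp(2\pi i\alpha)$. We write $[\,\cdot\,]$ for the indicator of a statement. The parameters $g,\lambda,\eta,\tau,M,A$ below are fixed before $x$ tends to infinity, and implied constants may depend on them unless we say otherwise.

We require Gallagher's prime number theorem \cite[Theorem 7]{G}, in the form given by Montgomery and Vaughan \cite[Lemmas 4.1 and 4.3]{MV}. It supplies an absolute constant $\gamma\in(0,1/10)$, and for each large $x$ a number $\ell_0$, such that
\begin{equation}\label{gal}
\sum_{\substack{q\le x^\gamma\\ (q,\ell_0)=1}}\ \sideset{}{^*}\sum_{\chi\bmod q}
\Big|\sum_{p\in\cI}\chi(p)\log p-[q=1]\,Y\Big|\le \frac Y2
\end{equation}
for every interval $\cI\subset[0,x]$ of length $Y=x^{1-\gamma}$. The star indicates primitive characters. As in \cite{BFM}, we take for $\ell_0$ the largest prime factor of the exceptional modulus if there is one, and $\ell_0=1$ otherwise. In the first case $\ell_0$ tends to infinity with $x$, because the exceptional modulus does so and is squarefree apart from a factor at most $4$. Put
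$$ y=\frac{\log x}{(\log\log x)^2},\qquad W=\prod_{\ell\le y,\ \ell\ne\ell_0}\ell,\qquad B=\frac{\phi(W)}W\log x. $$
Then $\log W\ll y$ and $W/\phi(W)\asymp\log\log x$. A prime $\ell$ is called \emph{large} if $\ell>y$ and $\ell\ne\ell_0$. For a smooth compactly supported function $F$ on $\mathbb R$ let
$$ \Lambda_F(n)=\sum_{d\mid n}\mu(d)F\Big(\frac{\log d}{\log x}\Big), $$
where $d$ is restricted to products of large primes.

For a periodic function on $\ZZ$, let $\EE$ denote its mean over all residue classes modulo a period, and $\EE^*$ its mean over the reduced classes. Under either mean, residues modulo distinct primes are independent. A family of integral linear forms $L_i(r)=a_ir+b_i$, with coefficients bounded by a fixed power of $x$, is called \emph{regular} if the $a_i$ are non-zero, no two forms are proportional, and no large prime divides both $a_i$ and $b_i$. When the mean is $\EE^*$ we also require that $b_i\neq0$.

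\begin{lemma}\label{moments}
Fix positive integers $s,k_1,\dots,k_s$ and smooth compactly supported functions $F_{i,h}$ $(i\le s,\ h\le k_i)$. Uniformly for regular families $L_1,\dots,L_s$ one has
$$ \EE\prod_{i\le s}\prod_{h\le k_i}\Lambda_{F_{i,h}}(L_i)=\Big(\prod_{i\le s}c(F_{i,1},\dots,F_{i,k_i})+o(1)\Big)B^{-s}. $$
The constants $c$ depend only on the functions indicated, and
$$ c(F)=-F'(0),\qquad c(F,G)=\int_0^\infty F'(v)G'(v)\,dv. $$
The same holds with $\EE^*$ in place of $\EE$.
\end{lemma}

\begin{proof}
We follow the Fourier method of Green and Tao \cite[Appendix D]{GT}. Write
$$ F_{i,h}(v)=\int_{\mathbb R} f_{i,h}(\xi)\exp(-(1+\mathrm i\xi)v)\,d\xi $$
with rapidly decreasing $f_{i,h}$, and put $z_{i,h}=(1+\mathrm i\xi_{i,h})/\log x$. The mean in question is the integral of $\prod_{\ell\text{ large}}E_\ell$ against $\prod f_{i,h}(\xi_{i,h})$, where $E_\ell$ is the mean of
$$ \prod_{i,h}\big(1-\ell^{-z_{i,h}}[\ell\mid L_i]\big). $$
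One has $E_\ell=1+O(\ell^{-1-1/\log x})$. This justifies the rearrangement and bounds the Euler product by a power of $\log x$. We may therefore restrict to $|\xi_{i,h}|\le(\log x)^{1/2}$.

Let $\Delta$ be the product of the $a_i$, of the numbers $a_ib_j-a_jb_i$ with $i<j$ and, in the case of $\EE^*$, of the $b_i$. Then $1\le|\Delta|\le x^{O(1)}$, whence
$$ \sum_{\ell\mid\Delta,\ \ell>y}\frac1\ell\le\sum_{y<\ell\le\log x}\frac1\ell+O\Big(\frac1{\log\log x}\Big)=o(1). $$
If $\ell\nmid\Delta$, the events $\ell\mid L_i$ are disjoint and have probability $1/\ell+O(\ell^{-2})$. Hence
$$ E_\ell=1+\frac1\ell\sum_i\sum_{\mathcal A}(-1)^{|\mathcal A|}\ell^{-z_{i,\mathcal A}}+O(\ell^{-2}), $$
where $\mathcal A$ runs over the non-empty subsets of $\{1,\dots,k_i\}$ and $z_{i,\mathcal A}=\sum_{h\in\mathcal A}z_{i,h}$. If $\zeta_*$ is the Euler product of the zeta function over the large primes, it follows that
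$$ \prod_{\ell\text{ large}}E_\ell=(1+o(1))\prod_i\prod_{\mathcal A}\zeta_*(1+z_{i,\mathcal A})^{(-1)^{|\mathcal A|}}. $$
In our range $z_{i,\mathcal A}\log y=o(1)$, and so $\zeta_*(1+z_{i,\mathcal A})=(1+o(1))B/(z_{i,\mathcal A}\log x)$. Since $\sum_{\mathcal A}(-1)^{|\mathcal A|}=-1$, the last product is
$$ (1+o(1))B^{-s}\prod_i\prod_{\mathcal A}\Big(\sum_{h\in\mathcal A}(1+\mathrm i\xi_{i,h})\Big)^{(-1)^{|\mathcal A|+1}}. $$
This kernel has polynomial growth, so integration gives the asymptotic formula. The factor belonging to $i$ is $1+\mathrm i\xi$ when $k_i=1$, and $(1+\mathrm i\xi)(1+\mathrm i\xi')/(2+\mathrm i\xi+\mathrm i\xi')$ when $k_i=2$. These yield the stated constants.
\end{proof}

Fix once and for all a smooth compactly supported function $F$, with $0\le F\le1$, that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. Put $\kappa=\int_0^\infty F'(v)^2dv$. Given $\tau>0$ and a positive integer $M$, let $J=2^M$ and
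$$ t_m=2^{1-m}\tau,\qquad F_m(v)=F(v/t_m),\qquad \Lambda_m=\Lambda_{F_m}\qquad(1\le m\le M). $$
On $[0,\infty)$ the derivative $F_m'$ vanishes outside $(t_m/2,t_m)$. Therefore
\begin{equation}\label{orth}
c(F_m)=0,\qquad c(F_m,F_{m'})=[m=m']\,\kappa/t_m .
\end{equation}

Consider a family of forms $L_i$ $(i\in I)$. For $S\subset I$ and $\mathbf m\in\{1,\dots,M\}^S$ put $T(\mathbf m)=\sum_{h\in S}t_{m_h}$, and define
\begin{equation}\label{Z}
Z=\sum_{S\subset I}\Big(-\frac1M\Big)^{|S|}\sum_{\mathbf m}\,[T(\mathbf m)\le2\tau]\prod_{h\in S}\Lambda_{m_h}(L_h).
\end{equation}
Only sets with $|S|\le J$ contribute. For $i\in I$ we also define
\begin{equation}\label{Zi}
Z_i=\Lambda_1(L_i)\sum_{S\subset I\setminus\{i\}}\Big(-\frac1M\Big)^{|S|}\sum_{\mathbf m}\omega(T(\mathbf m))\prod_{h\in S}\Lambda_{m_h}(L_h),
\end{equation}
where
$$ \omega(T)=[T\le2\tau]-\frac1M\sum_{m\le M}[T+t_m\le2\tau]. $$
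If $L_i(r)$ has no prime factor up to $x^\tau$, then $\Lambda_m(L_i(r))=1$ for all $m$. On grouping the terms for $S$ and $S\cup\{i\}$ in \eqref{Z}, we see that
\begin{equation}\label{del}
Z(r)=Z_i(r)\quad\text{if $L_i(r)$ has no prime factor up to $x^\tau$.}
\end{equation}
Note also that $0\le\omega(T)\le1$, and that $\omega(T)=0$ unless $\tau<T\le2\tau$.

\begin{lemma}\label{weight}
There is a polynomial $P$, depending only on $\tau$ and $M$, with non-negative coefficients and $P(0)=1$, such that the following holds for both means. Uniformly for regular families, and with $\rho=|I|/B$, one has
\begin{gather}
\EE Z^2=P(\rho)+o\big((1+\rho)^{2J}\big),\qquad \EE Z^4\ll(1+\rho)^{4J},\label{w1}\\
\sum_{i\in I}\EE Z_i^2\le\frac{(\kappa\rho/\tau)^2}{M}P(\rho)+o\big((1+\rho)^{2J+1}\big).\label{w2}
\end{gather}
If the family remains regular when two further forms $L',L''$ are adjoined, then
\begin{equation}\label{w3}
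\EE\, Z^2\Lambda_1(L')^2\Lambda_1(L'')^2=\Big(\frac{\kappa}{\tau B}\Big)^2\Big(P(\rho)+o\big((1+\rho)^{2J}\big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Expand $Z^2$ and apply Lemma \ref{moments} to each term. There are $O(|I|^s)$ terms that involve exactly $s$ forms, and $s\le2J$. The errors therefore add up to $o((1+\rho)^{2J})$. By \eqref{orth}, a main term vanishes unless the two pairs $(S,\mathbf m)$ coincide. Since $\binom{|I|}jB^{-j}=\rho^j/j!+O((1+\rho)^j/B)$, we obtain the first part of \eqref{w1} with
$$ P(\rho)=\sum_{j\ge0}\frac{\rho^j}{j!}\sum_{m_1,\dots,m_j}[T(\mathbf m)\le2\tau]\,w_{m_1}\cdots w_{m_j},\qquad w_m=\frac{\kappa}{M^2t_m}. $$
The same argument gives \eqref{w3}. For $Z^4$ we only use that a term involving $s$ forms has mean $O(B^{-s})$.

In the same way, the left hand side of \eqref{w2} is $(\kappa\rho/\tau)P_1(\rho)+o((1+\rho)^{2J+1})$, where $P_1$ is defined like $P$, but with $\omega(T)^2$ in place of $[T\le2\tau]$. Now
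$$ \omega(T(\mathbf m))^2\le\tau^{-1}(t_{m_1}+\dots+t_{m_j})\,[T(\mathbf m)\le2\tau]. $$
By symmetry we may replace the sum in parentheses by $jt_{m_j}$. We then keep the restriction on $T$ only for the first $j-1$ indices, and find that
$$ P_1(\rho)\le\frac\rho\tau\Big(\sum_{m\le M}t_mw_m\Big)P(\rho)=\frac{\kappa\rho}{\tau M}P(\rho). $$
This proves \eqref{w2}.
\end{proof}

\section{Primes in blocks}

We begin with a consequence of \eqref{gal}. Let $f\ge0$ be a linear combination of functions $e(\alpha r)$, where the $\alpha$ are rationals with denominators at most $x^\gamma$ and coprime to $\ell_0$. On the integers coprime to all these denominators, $f$ is a linear combination of primitive characters that occur in \eqref{gal}. The coefficient of $\chi$ is $\EE^*(f\bar\chi)$, which has modulus at most $\EE^*f$. Hence, for every interval $\cI\subset[x^{1/2},x]$ of length $Y$,
\begin{equation}\label{pos}
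\frac12Y\,\EE^*f\le\sum_{p\in\cI}f(p)\log p\le\frac32Y\,\EE^*f .
\end{equation}

Fix $\eta\in(0,1/100]$, and from now on put
$$ \delta=\min(\gamma,\eta)/20,\qquad\tau=\delta/10 . $$
Let $H$ be an integer with $x^\eta\le H\le x^{2\eta}$. Let $\cU$ be a set of $U$ consecutive integers, with $UH\ge x/3$, such that the union $\cJ$ of the \emph{blocks} $[uH,(u+1)H)$ with $u\in\cU$ lies in $[x^{1/2},x]$.

We say that a function $\Phi$ on $\ZZ^2$ has \emph{level} at most $Q$ and \emph{norm} at most $N$ if it is a finite sum
\begin{equation}\label{rep}
\Phi(r,u)=\sum_\nu c_\nu\, e(\alpha_\nu r+\xi_\nu u),\qquad\sum_\nu|c_\nu|\le N,
\end{equation}
where the $\xi_\nu$ are real and the $\alpha_\nu$ are rationals with denominators at most $Q$ and coprime to $\ell_0$. Norms are subadditive and submultiplicative. We abbreviate $\Phi(n,\lfloor n/H\rfloor)$ to $\Phi(n)$.

Fix a smooth function $\psi$ supported in $(0,1)$, with $0\le\psi\le2$ and integral $1$. For a function $f$ on the integers and for $\Phi$ as in \eqref{rep}, put
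$$ \cS(f)=\frac1{UH}\sum_{p\in\cJ}\psi(\{p/H\})f(p)\log p,\qquad \cE(\Phi)=\frac1U\sum_{u\in\cU}\EE^*\Phi(\cdot,u). $$

\begin{lemma}\label{transfer}
If $\Phi\ge0$ has level and norm at most $x^\delta$, then
$$ \tfrac12\cE(\Phi)-O(x^{-\delta})\le\cS(\Phi)\le\tfrac32\cE(\Phi)+O(x^{-\delta}). $$
\end{lemma}

\begin{proof}
For real $t$ let $\Phi^\sharp(r,t)=\sum_{u\in\ZZ}\psi(t-u)\Phi(r,u)$. By Poisson summation,
$$ \Phi^\sharp(r,t)=\sum_\nu c_\nu\sum_{h\in\ZZ}\hat\psi(\xi_\nu+h)\,e\big(\alpha_\nu r+(\xi_\nu+h)t\big). $$
Let
$$ G(s)=\sum_{p\in\cJ}\Phi^\sharp\Big(p,\frac{p+s}H\Big)\log p, $$
so that $G(0)=UH\cS(\Phi)$. We claim that
\begin{equation}\label{shift}
G(s)-G(0)\ll x^{1-\delta}\qquad(0\le s\le Y).
\end{equation}
Write $\beta=(\xi_\nu+h)/H$ and $f(\alpha)=\sum_{p\in\cJ}e(\alpha p)\log p$. Then
$$ G(s)-G(0)=\sum_{\nu,h}c_\nu\,\hat\psi(\xi_\nu+h)\,(e(\beta s)-1)f(\alpha_\nu+\beta). $$
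The terms with $|\beta|>H^{-1/2}$ are negligible, because $\hat\psi$ decays rapidly. For the others it suffices to show that $(e(\beta s)-1)f(\alpha_\nu+\beta)\ll x^{1-2\delta}$. If $|\beta|\le x^{\gamma/2-1}$ this is clear, since then $\beta s\ll x^{-\gamma/2}$.

Suppose that $x^{\gamma/2-1}<|\beta|\le H^{-1/2}$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\le2/|\beta|$ and $|\alpha_\nu+\beta-a/q|\le|\beta|/(2q)\le q^{-2}$. It differs from $\alpha_\nu$, and so $1/(qx^\delta)\le|\alpha_\nu-a/q|\le\frac32|\beta|$. Thus $x^{\eta/2-\delta}\ll q\ll x^{1-\gamma/2}$. Vinogradov's estimate \cite[Chapter 25]{D} now gives
$$ f(\alpha_\nu+\beta)\ll\big(xq^{-1/2}+x^{4/5}+(xq)^{1/2}\big)(\log x)^4\ll x^{1-2\delta}, $$
and \eqref{shift} follows.

We average \eqref{shift} over $s$ and obtain
$$ G(0)=\frac1Y\int\sum_{p\in\cJ\cap[v-Y,v]}\Phi^\sharp(p,v/H)\log p\,dv+O(x^{1-\delta}). $$
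The $v$ for which $[v-Y,v]$ is not contained in $\cJ$ contribute $O(Yx^\delta\log x)$. For all other $v$, we apply \eqref{pos} to the non-negative function $\Phi^\sharp(\cdot,v/H)$. The integral of $\EE^*\Phi^\sharp(\cdot,v/H)$ over these $v$ is $UH\cE(\Phi)+O(Yx^\delta)$. The lemma follows.
\end{proof}

\section{Linear forms -- Proof of Theorems \ref{fact} and \ref{forms}}

With the next section in mind, we allow the forms to depend on the block. A \emph{$\lambda$-system} consists of an index set $I$ with $|I|\le\lambda\log x$ and, for each $i\in I$ and $u\in\ZZ$, an integral form $L_{i,u}(r)=a_ir+b_i(u)$ and a number $\eps_i(u)\in\{0,1\}$. The form is called \emph{active} if $\eps_i(u)=1$. We impose three conditions.
\begin{enumerate}
\item[(i)] For each $u\in\cU$, no two active forms are proportional, and the coefficients of each are coprime, non-zero and at most $x^\lambda$ in modulus.
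\item[(ii)] For each $i\in I$ and $d\ge1$, the function $\eps_i(u)[d\mid L_{i,u}(r)]$ has a representation \eqref{rep} with $N=(\log x)^4$ in which all denominators divide $d$.
\item[(iii)] One has
$$ \frac1U\sum_{u\in\cU}\ \sum_{i:\ \eps_i(u)=1}\frac{|a_ib_i(u)|}{\phi(|a_ib_i(u)|)}\le\lambda\log x. $$
\end{enumerate}

We say that $i$ \emph{survives} at $(r,u)$ if $L_{i,u}$ is active and $(L_{i,u}(r),W)=1$. Let $\sigma_i(r,u)$ be the indicator of this event, and put
$$ \rho(r,u)=\frac1B\sum_{i\in I}\sigma_i(r,u),\qquad\rho_0=\frac{\lambda W}{\phi(W)}. $$
Then $0\le\rho\le\rho_0\asymp\log\log x$. Let $Z(r,u)$ and $Z_i(r,u)$ be the values at $r$ of \eqref{Z} and \eqref{Zi} for the family of surviving forms, with $Z_i=0$ if $i$ does not survive. Given $A\ge1$, our weight is
$$ \Phi=\Theta Z^2,\qquad\text{where}\qquad\Theta=(1-\rho/\rho_0)^{\lceil A\rho_0\rceil}. $$
The factor $\Theta$ takes the place of a sharp cut-off on $\rho$, whose norm we could not control. It satisfies
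\begin{equation}\label{damp}
0\le\Theta\le \exp(-A\rho),\qquad\text{and}\qquad\Theta\ge \exp(-4A\rho)\quad\text{if }\rho\le\rho_0/2 .
\end{equation}

By (ii) and M\"obius inversion, $\sigma_i$ has norm at most $\exp(y)$, with denominators dividing $W$. Likewise $\sigma_i\Lambda_m(L_{i,u})$ has norm at most $\exp(y)x^{t_m}$, with each denominator dividing $Wd$ for some $d\le x^{t_m}$ composed of large primes. Since $y\rho_0=o(\log x)$, the level and norm of $\Theta$ are $x^{o(1)}$. We obtain $Z$ by inserting a factor $\sigma_h$ for each $h\in S$ in \eqref{Z}, and similarly for $Z_i$. Hence the level and the norm are at most
\begin{equation}\label{norms}
x^{4\tau+o(1)}\ \text{ for }\Phi,\qquad x^{6\tau+o(1)}\ \text{ for }\Theta Z_i^2,\qquad x^{8\tau+o(1)}\ \text{ for }\Phi^2 .
\end{equation}
In particular, Lemma \ref{transfer} applies to all these functions.

Finally, put $V=\cE(\Theta P(\rho))$. Let $\cG$ be the set of all integers $n\in\cJ$ such that, with $u=\lfloor n/H\rfloor$, the value $L_{i,u}(n)$ of every active form has a prime factor not exceeding $x^\tau$.

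\begin{lemma}\label{main}
The parameters $M$ and $A$ can be chosen, in terms of $\lambda$ and $\eta$, so that for all large $x$ and all $\lambda$-systems one has
$$ V\gg1,\qquad\cS(\Phi^2)\ll1,\qquad\cS(\Phi 1_\cG)\ge V/3 . $$
\end{lemma}

\begin{proof}
Let $ar+b$ be an active form, and let $r$ be a random reduced residue modulo $\ell$. The probability that $\ell\nmid ar+b$ is $1$ if $\ell\mid ab$, and is $(\ell-2)/(\ell-1)\le1-1/\ell$ otherwise. So the form survives with probability at most $(\phi(W)/W)\,|ab|/\phi(|ab|)$, and (iii) gives $\cE(\rho)\le\lambda$. Thus $\rho\le2\lambda$ for at least half of the pairs $(r,u)$, where $r$ is a reduced residue modulo $W$ and $u\in\cU$. By \eqref{damp}, and since $P(\rho)\ge1$,
$$ V\ge\tfrac12\exp(-8A\lambda). $$

We choose $M\ge100(10\kappa\lambda/\tau)^2$. This determines $P$. We then choose $A$ so large that
$$ \exp(-A\rho)(\kappa\rho/\tau)^2P(\rho)\le\tfrac1{200}\exp(-8A\lambda)\qquad\text{for all }\rho\ge10\lambda . $$
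On distinguishing the cases $\rho\le10\lambda$ and $\rho>10\lambda$, we see that always
\begin{equation}\label{cases}
\Theta\,\frac{(\kappa\rho/\tau)^2}MP(\rho)\le\frac{\Theta P(\rho)+V}{100}.
\end{equation}

Fix $u\in\cU$ and a reduced class of $r$ modulo $W$. This fixes $\rho$, $\Theta$ and the family of surviving forms, which is regular by (i). The residues of $r$ modulo large primes are independent of the class modulo $W$, so Lemma \ref{weight} applies. By \eqref{damp}, the product of $\Theta$ with any fixed power of $1+\rho$ is bounded. After averaging, and using \eqref{cases}, we find that
$$ \cE(\Phi)=V+o(1),\qquad\cE(\Phi^2)\ll1,\qquad\sum_{i\in I}\cE(\Theta Z_i^2)\le\frac V{50}+o(1). $$

If $n\in\cJ$ is not in $\cG$, then the value of some active form has no prime factor up to $x^\tau$. This form survives, and \eqref{del} gives $\Phi(n)=\Theta(n)Z_i(n)^2$ for its index $i$. Hence Lemma \ref{transfer} yields
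$$ \cS(\Phi 1_\cG)\ge\cS(\Phi)-\sum_{i\in I}\cS(\Theta Z_i^2)\ge\frac V2-\frac{3V}{100}-o(1)\ge\frac V3 . $$
The same lemma gives $\cS(\Phi^2)\ll1$.
\end{proof}

We remove the weight with Cauchy's inequality. For any set $\cG'$ one has $\cS(\Phi1_{\cG'})^2\le\cS(\Phi^2)\cS(1_{\cG'})$, and therefore
\begin{equation}\label{cauchy}
\cS(\Phi1_{\cG'})\gg1\quad\text{implies}\quad\#\{p\in\cG'\cap\cJ\}\gg x/\log x .
\end{equation}

\begin{proof}[Proof of Theorem \ref{forms}]
Take $\eta=1/100$ and $H=\lceil x^\eta\rceil$, and let $\cJ$ be the union of all blocks contained in $[x/2,x]$. We declare the forms $a_ir+b_i$ active for all $u$. Condition (i) is clear, (ii) follows from the orthogonality of additive characters, and \eqref{mass} gives both (iii) and $|I|\le\lambda\log x$. By Lemma \ref{main} and \eqref{cauchy}, there are $\gg x/\log x$ primes $p\in[x/2,x]$ for which every $a_ip+b_i$ has a prime factor up to $x^\tau$. It remains to discard the $O(x^\tau\log x)$ primes for which some $|a_ip+b_i|$ is at most $x^\tau$.
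\end{proof}

\begin{proof}[Proof of Theorem \ref{fact}]
There are $O(\log x/\log\log x)$ values of $k$ with $k!\le x$, and for each of them $k!/\phi(k!)\ll\log\log x$. Hence the pairs $(1,-k!)$ satisfy \eqref{mass} with an absolute constant $\lambda$, and Theorem \ref{forms} applies for every large $x$.
\end{proof}

\section{Digits -- Proof of Theorem \ref{digits}}

It suffices to find $\gg x/\log x$ suitable primes in $\cJ=[x/g,x)$ when $x=g^k$ and $k$ is large. The number $\eta$ will be chosen at the end, in terms of $g$ alone. Let $w$ be the least multiple of $4$ with $g^w\ge x^\eta$, and take $H=g^w$. Then $\cJ$ is a union of blocks. Since $x$ is large, every prime factor of $g$ divides $W$.

For $n\in\cJ$ put $n^{(j)}=\lfloor n/g^j\rfloor$, and let $n_j=n^{(j)}-gn^{(j+1)}$ be the digit at the place $j$. Thus $n_{k-1}\ne0$ and $n_k=0$. With $0\le c<g$, we consider the following \emph{edits} $n'$ of $n$:
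$$
\begin{array}{llll}
\text{insertion}&(0\le j\le k):& n'=n+g^j\big((g-1)n^{(j)}+c\big),&\text{active if }c\ne n_j;\\[2pt]
\text{deletion}&(0\le j<k):& n'=n-g^j\big(n^{(j)}-n^{(j+1)}\big),&\text{active if }n_{j+1}\ne n_j;\\[2pt]
\text{change}&(0\le j<k):& n'=n+g^j(c-n_j),&\text{active if }c\ne n_j.
\end{array}
$$
We omit the change of the leading digit to $0$, which has the same result as deleting it. An inactive insertion or deletion at a place $j<k$ has the same result as the corresponding edit at the place $j+1$. Hence every number that occurs in Theorem \ref{digits} is an active edit.

The active edits of $n$ are distinct from each other and from $n$. Indeed, insertions are at least $g^k$, changes lie in $[g^{k-1},g^k)$, and deletions are less than $g^{k-1}$. Within each type, $j$ is the lowest place at which $n'$ and $n$ differ, and $c$ is the digit of $n'$ at that place.

We now set up a system. For $j\ge w$ one has $n^{(j)}=\lfloor u/g^{j-w}\rfloor$, where $u=\lfloor n/H\rfloor$. So each edit at a place $j\ge w$ has the form $n+b(u)$, and its activity depends only on $u$. We use these formulae for all $u\in\ZZ$. To these forms we add the forms $r+cg^j$ with $1\le|c|<g$ and $0\le j<w$, which are always active. They account for the changes at places below $w$.

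This is a $\lambda$-system for some $\lambda$ depending only on $g$. Clearly $|I|\ll_g\log x$. Condition (i) follows from the distinctness of the active edits, because their shifts $b(u)$ are non-zero multiples of $H$, while the added shifts are less than $H$ in modulus.

For (ii), let $G$ be a positive integer and $\beta$ be real. Then
\begin{equation}\label{floor}
e(\beta\lfloor u/G\rfloor)=e(\beta u/G)\,e(-\beta\{u/G\})\quad\text{has norm }O(\log2G).
\end{equation}
Indeed, the second factor has period $G$, and its Fourier coefficients are geometric sums, of size $O(\min(1,\,G^{-1}\|(\beta+h)/G\|^{-1}))$ for $h$ modulo $G$. We expand $[d\mid r+b(u)]$ in additive characters modulo $d$. We expand the activity, which depends only on $n^{(j)}$ modulo $g^2$, in the same way. Each resulting term contains at most three factors \eqref{floor}, and so the norm is $O_g((\log x)^3)$.

For (iii), write the shift of an edit as $g^jb'$. For changes, and for $j=k$, one has $|b'|<g$. In the other cases $n^{(j)}$ is uniformly distributed over $[g^{k-j-1},g^{k-j})$ as $u$ runs over $\cU$. Moreover $1\le|b'|\le g^{k-j+1}$, and each value of $b'$ arises from at most two values of $n^{(j)}$. Since $\sum_{m\le X}m/\phi(m)\ll X$, each index contributes $O_g(1)$ to the mean in (iii).

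Let $\Phi$, $V$ and $\cG$ be as in Lemma \ref{main} for this system. It remains to deal with the insertions and deletions at places $j<w$, which we call \emph{low} edits.

\begin{lemma}\label{low}
Let $\mathcal B$ be the set of all $n\in\cJ$ for which some active low edit is prime. There is a number $C_g$, depending only on $g$, such that $\cS(\Phi1_{\mathcal B})\le C_g\eta V$ for all large $x$.
\end{lemma}

\begin{proof}
In this proof, constants implied by $\ll_g$ depend only on $g$, once $x$ is large in terms of all parameters. Fix a low edit $n\mapsto n'$ at the place $j$, and let $\eps(n)$ be the indicator of its activity. Put
$$ \Xi=\sum_{n\in\cJ}\eps(n)\Phi(n)\,[n\text{ and }n'\text{ are prime}] $$
and
$$ \Psi(n)=\eps(n)\,[(nn',W)=1]\,\Phi(n)\Lambda_1(n)^2\Lambda_1(n')^2. $$
Then $\Psi\ge0$. Since $n'\ge g^{k-2}$, we have $\Psi(n)=\eps(n)\Phi(n)$ whenever $n$ and $n'$ are prime.

\smallskip
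\emph{Step 1: sifting beyond the level of the weight.} We show that
\begin{equation}\label{step1}
\Xi\ll_g\tau^2\sum_{n\in\cJ}\Psi(n)+O(x^{1-\tau}).
\end{equation}
Fix $n$ modulo $g^{j+1}$, and use $v=n^{(j+1)}$ as the variable. It runs over an interval of length $X\ge x^{1/2}$. Both $n$ and $n'$ are linear in $v$, with slopes $g^{j+1}$ and $g^{j+1\pm1}$. If these two forms are proportional, then one is $g$ times the other, and $\Psi$ vanishes on the whole class. We may therefore suppose that they are not.

We have $\lfloor n/H\rfloor=\lfloor v/g^{w-j-1}\rfloor$, and $\eps(n)$ has period $g$ in $v$. By \eqref{norms} and \eqref{floor}, the function $\Psi$ is a linear combination of functions $e(\beta v)$ whose coefficients have $\ell^1$-norm at most $x^{8\tau+o(1)}$.

Let $z=x^{10\tau}$, and let $\Pi$ be the product of the primes in $(z,x^{1/1000}]$. For $d\mid\Pi$ let $\nu(d)$ be the number of classes $v$ modulo $d$ with $d\mid nn'$. Then $\nu(\ell)=2$, except for $O(1)$ primes $\ell\mid\Pi$ that divide the determinant of the two forms, where $\nu(\ell)=1$. The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} supplies numbers $\theta_d$, with $|\theta_d|\le1$ and supported on the divisors $d\le x^{1/10}$ of $\Pi$, such that $\sum_{d\mid m}\theta_d\ge[(m,\Pi)=1]$ for all $m$, and
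$$ \theta:=\sum_d\theta_d\frac{\nu(d)}d\ll_g\prod_{\ell\mid\Pi}\Big(1-\frac{\nu(\ell)}\ell\Big)\ll_g\tau^2 . $$

Expand $\sum_{d\mid nn'}\theta_d$ in additive characters of $v$. The constant term is $\theta$. Every other frequency has a reduced denominator $d'>z$, and its coefficient is at most $\sum_{d'\mid d\mid\Pi}\nu(d)/d\ll1/z$ in modulus. The frequencies are $x^{-1/5}$-spaced modulo $1$. Hence, uniformly in $\beta$,
$$ \sum_ve(\beta v)\Big(\sum_{d\mid nn'}\theta_d-\theta\Big)\ll\frac{X+x^{1/5}\log x}z\ll\frac Xz . $$
The contribution of our class to $\Xi$ is therefore at most
$$ \sum_v\Psi\sum_{d\mid nn'}\theta_d=\theta\sum_v\Psi+O(Xx^{-\tau}). $$
Summing over the classes gives \eqref{step1}.

\smallskip
\emph{Step 2: the mean of $\Psi$.} We split $\cJ$ into arithmetic progressions of length $g^{w/4}$, as follows. If $j\ge w/2$, we fix all digits except those at the places in $[0,w/4)$. If $j<w/2$, we fix all digits except those at the places in $[3w/4,w)$. On each progression, $u$ and $\eps(n)$ are constant, and $n'$ is a linear function of the running variable. We split further according to the class of this variable modulo $W$. The resulting progressions have length at least $x^{\eta/5}$. On each of them $n$ and $n'$ are constant modulo $W$, and so $\rho$, $\Theta$ and the set of surviving indices are constant.

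Consider one such progression, with $\eps(n)=1$ and $(nn',W)=1$. We claim that $n$, $n'$ and the surviving $L_{i,u}(n)$ form a regular family in the running variable. Their slopes have no large prime factors, and the ratio of any two slopes is $1$ or $g^{\pm1}$. Proportionality with ratio $g^{\pm1}$ is impossible, because all values are coprime to $W$. Proportionality with ratio $1$ is impossible because the values are distinct. Here we use that $|n'-n|\ge g^{k-1}/2>H$, so that $n'$ is not one of the added forms.

The function $Z^2\Lambda_1(n)^2\Lambda_1(n')^2$ is a linear combination of indicators of residue classes, with coefficients of $\ell^1$-norm at most $x^{8\tau+o(1)}$. As $\tau\le\eta/200$, its average over the progression differs from its mean $\EE$ by $O(x^{-\tau})$. We apply \eqref{w3}. After multiplication by $\Theta$, the error term inside the parentheses there is $o(1)$, by \eqref{damp}, and so is at most $V$. Together with \eqref{step1}, this gives
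\begin{equation}\label{step2}
\Xi\ll_g B^{-2}\sum_{n\in\cJ}[(nn',W)=1]\,\big(\Theta(n)P(\rho(n))+V\big)+O(x^{1-\tau}).
\end{equation}
Note that the powers of $\tau$ have cancelled in the main term.

\smallskip
\emph{Step 3: the small primes.} The function $\Theta P(\rho)+V$ depends only on $u$ and on the class $a$ of $n$ modulo $W$. Its sum over $u\in\cU$ and the reduced classes $a$ is $2VU\phi(W)$. For given $u$ and $a$, the number of $n$ with $(n',W)=1$ is trivially at most $2H/W$.

We can do better when $g^j\ge W$ and $g^{w-j-1}\ge W$. Fix $n_j$ and write
$$ n=uH+g^{j+1}v_1+n_jg^j+v_2,\qquad0\le v_1<g^{w-j-1},\quad0\le v_2<g^j . $$
The map $(v_1,v_2)\mapsto(n,n')$ is affine, and its determinant is $\pm(g-1)$ times a power of $g$. It is thus invertible modulo $W_1$, the largest divisor of $W$ coprime to $g(g-1)$. So within the block, each pair of classes modulo $W_1$ is taken by $(n,n')$ at most $4H/W_1^2$ times. The number of $n$ in question is therefore at most
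$$ 4H\phi(W_1)/W_1^2\ll_gH\phi(W)/W^2 . $$
For these $j$ it follows from \eqref{step2}, and from $V\gg1$, that
$$ \Xi\ll_g\frac{VUH}{(\log x)^2}. $$
For the other $O(y)$ values of $j$, the same bound holds with an additional factor $W/\phi(W)\ll\log\log x$.

Our edit contributes at most $2\Xi(\log x)/(UH)$ to $\cS(\Phi1_{\mathcal B})$, and there are $g+1$ low edits at each place. Hence
$$ \cS(\Phi1_{\mathcal B})\ll_g\frac{w+y\log\log x}{\log x}\,V\ll_g\eta V . \qedhere $$
\end{proof}

Now choose $\eta=\min(1/100,\,1/(6C_g))$. By Lemmas \ref{main} and \ref{low},
$$ \cS(\Phi1_{\cG\setminus\mathcal B})\ge V/6\gg1 . $$
By \eqref{cauchy}, the set $\cG\setminus\mathcal B$ contains $\gg x/\log x$ primes $p$. For each of them, every active edit either has a prime factor up to $x^\tau$, or is a low edit and not prime. All edits are at least $g^{k-2}$, except possibly for the deletion of the leading digit. We discard the $O(x^\tau)$ primes for which this deletion leaves a number not exceeding $x^\tau$. For the remaining primes, all active edits are composite. This completes the proof of Theorem \ref{digits}.

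\section{An unavoidable family}

Finally we show that the order $\log x/\log\log x$, mentioned after Theorem \ref{forms}, is best possible. Let $p\in[x/2,x]$. We apply \eqref{pos} to the indicator of the class of $p$ modulo $W$, and sum over disjoint intervals. It follows that $[x/8,3x/8]$ contains at least $x/(9\phi(W)\log x)$ primes in this class. Each of them equals $p-b$ for a multiple $b$ of $W$ in $(0,x]$. So, if such a multiple $b$ is chosen uniformly at random, then $p-b$ is prime with probability at least $1/(9B)$.

Given $C\ge1$, choose $\lceil9CB\rceil$ multiples independently. For each $p$, the probability that none of the numbers $p-b$ is prime is at most $\exp(-C)$. Hence there is a set of $O(C\log x/\log\log x)$ shifts $b\le x$ for which the proportion of primes $p\in[x/2,x]$ with all $|p-b|$ composite is at most $\exp(-C)$. The implied constant is absolute, and the proportion tends to zero if $C$ tends to infinity with $x$, however slowly.

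\begin{thebibliography}{99}
\bibitem{BFM} Banks, W. D.; Freiberg, T.; Maynard, J. On limit points of the sequence of normalized prime gaps. Proc. London Math. Soc. 113 (2016), 515--539.
\bibitem{B} Bloom, T. F. Erd\H os Problems, Problem 1059. www.erdosproblems.com/1059.
\bibitem{D} Davenport, H. Multiplicative number theory. Third edition. Springer, New York, 2000.
\bibitem{E} Erd\H os, P. Solution to Problem 1029. Math. Mag. 52 (1979), 180--181.
\bibitem{FKNS} Filaseta, M.; Kozek, M.; Nicol, C.; Selfridge, J. Composites that remain composite after changing a digit. J. Comb. Number Theory 2 (2010), 25--36.
\bibitem{FS} Filaseta, M.; Southwick, J. Primes that become composite after changing an arbitrary digit. Math. Comp. 90 (2021), 979--993.
\bibitem{G} Gallagher, P. X. A large sieve density estimate near $\sigma=1$. Invent. Math. 11 (1970), 329--339.
\bibitem{GT} Green, B.; Tao, T. Linear equations in primes. Ann. of Math. 171 (2010), 1753--1850.
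\bibitem{Guy} Guy, R. K. Unsolved problems in number theory. Third edition. Springer, New York, 2004.
\bibitem{HK} Harman, G.; K\'atai, I. Primes with preassigned digits II. Acta Arith. 133 (2008), 171--184.
\bibitem{HP} Hopper, J.; Pollack, P. Digitally delicate primes. J. Number Theory 168 (2016), 247--256.
\bibitem{IK} Iwaniec, H.; Kowalski, E. Analytic number theory. American Mathematical Society, Providence, 2004.
\bibitem{M} Maynard, J. Small gaps between primes. Ann. of Math. 181 (2015), 383--413.
\bibitem{MV} Montgomery, H. L.; Vaughan, R. C. The exceptional set in Goldbach's problem. Acta Arith. 27 (1975), 353--370.
\bibitem{O} OpenAI. Positive lower density of large prime gaps. Preprint, September 2026, github.com/openai/math.
\bibitem{R1} Radomskii, A. Large gaps between Romanoff numbers. arXiv:2609.38408.
\bibitem{R2} Radomskii, A. Additive complements to the primes and large gaps between Romanoff numbers. arXiv:2610.14127.
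\bibitem{S} Sun, X.-G. On a problem of Terence Tao. arXiv:1510.03944.
\bibitem{T} Tao, T. A remark on primality testing and decimal expansions. J. Aust. Math. Soc. 91 (2011), 405--413.
\end{thebibliography}
\end{document}
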